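# A direct optimization-based estimator of log-concave normalizing constants with optimal query complexity

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper determines, up to logarithmic factors, how many evaluations of a potential and its gradient are needed to compute the normalizing constant of a strongly log-concave density. For dimension $d\gtrsim\log(1/\varepsilon)$, condition number $\kappa\ge2$ and relative error $\varepsilon$, the answer is $d\min\{\sqrt\kappa,d\}/\varepsilon^2$. This closes, in all three parameters, the gap left by Ge, Lee and Lu. The estimator draws no samples from the density. The logarithm of the normalizing constant is first expressed through the expected optimal value of a randomly perturbed convex program, using a quantitative form of Parisi–Sourlas dimensional reduction. Coarse versions of the program are then solved many times, and their bias is corrected with a few fine ones. The matching lower bound uses products of smoothed random polyhedral functions, and it holds even if each query returns derivatives of every order.

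## 1. Introduction

This paper settles the query complexity of computing $Z=\int_{\mathbb R^d}e^{-f(x)}dx$ for a smooth, strongly convex potential $f$. Such integrals appear as marginal likelihoods, as partition functions, and as correction factors in importance sampling [1]. Evaluating $f$ is usually the expensive step, so cost is measured by the number of evaluations.

Polynomial-time methods go back to the volume algorithm of Dyer, Frieze and Kannan [2]. For general log-concave functions, later work [3, 4] reduced the accuracy-dependent cost to $\widetilde O(d^3/\varepsilon^2)$. The smooth, strongly convex case was studied by Brosse, Durmus and Moulines [5], and then by Ge, Lee and Lu [6], whose work is the closest to ours. They proved that $\widetilde O((d^{4/3}\kappa+d^{7/6}\kappa^{7/6})/\varepsilon^2)$ queries suffice and that $d^{1-o(1)}/\varepsilon^{2-o(1)}$ are necessary. These bounds differ polynomially in $d$, and the lower bound does not grow with $\kappa$.

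We improve both bounds to $d\min\{\sqrt\kappa,d\}/\varepsilon^2$, up to logarithms. The factor $\min\{\sqrt\kappa,d\}$ is the familiar cost of minimizing $f$. One integration therefore costs as much as $d/\varepsilon^2$ minimizations.

The upper bound rests on the discovery of Parisi and Sourlas [7] that a Gibbs distribution can be realized as the one-point law of a two-dimensional random field minimizing an energy. Rigorous versions appear in [8, 9]. We prove a finite-dimensional version for the free energy, with an explicit error and only $d\cdot\mathrm{polylog}$ variables. Estimating partition functions from randomly perturbed optima is also the idea of perturb-and-MAP methods [10, 11], whose exact form perturbs every configuration separately. Our discretization bias is removed by multilevel Monte Carlo [12], which [6] applied to Langevin dynamics. The lower bound combines a product construction, as in [6], with random polyhedra in the manner of Nazarov [13] and local smoothing as in Guzmán and Nemirovski [14].

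Section 2 states the result and compares it with sampling-based approaches. Section 3 develops the estimator, and Section 4 summarizes it. Section 5 gives the lower bound, and Section 6 concludes. The lemmas are proved in the appendices.

## 2. Normalizing Constant Estimation

Let $\kappa\ge2$ and $0<\varepsilon\le1/4$. Following the normalization of [6], let $\mathcal F_{d,\kappa}$ be the class of $f\in C^2(\mathbb R^d)$ with
$$I\preceq\nabla^2f\preceq\kappa I,\qquad f(0)=0,\qquad\nabla f(0)=0 .$$
A *first-order query* at $x$ returns $f(x)$ and $\nabla f(x)$. A *local query* returns the germ of $f$ at $x$, and hence all derivatives that exist there. A randomized algorithm *succeeds* if, for every $f\in\mathcal F_{d,\kappa}$, its output satisfies $|\widehat Z/Z-1|\le\varepsilon$ with probability at least $3/4$.

Existing methods connect a Gaussian to the target through intermediate densities and estimate the successive ratios of normalizing constants. This takes $\widetilde O(d/\varepsilon^2)$ samples [6], so faster samplers give faster integrators. The accelerated sampler of [15] uses $\widetilde O(\sqrt\kappa\,d^{1/4})$ queries per sample, which leads to $\widetilde O(d^{5/4}\sqrt\kappa/\varepsilon^2)$ if warm starts are supplied. For $\kappa=2$ and constant accuracy, one sample can be drawn with $d^{o(1)}$ queries [16].

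However, a sample requires $\exp(\Omega(\log^{1/3}d))$ queries even from a warm start [17]. Multiplying the number of samples by the worst-case cost of a sampler therefore cannot give the first part of the following theorem.

**Theorem 1.** *There are universal constants $C,c>0$ such that the following hold.*

*(a) Some algorithm succeeds using at most*
$$C\,\frac{d\min\{\sqrt\kappa,d\}}{\varepsilon^2}\,\log^{21}\frac{d\kappa}{\varepsilon}$$
*first-order queries. They can be made in $C\min\{\sqrt\kappa,d\}\log^7(d\kappa/\varepsilon)$ parallel rounds.*

*(b) If $d\ge C\log(d/\varepsilon)$, every algorithm that succeeds using at most $q$ local queries has*
$$q\ \ge\ c\,\frac{d\min\{\sqrt\kappa,d\}}{\varepsilon^2\log^5(d/\varepsilon)} .$$

Some restriction on $d$ is necessary in (b), because quadrature beats the rate $\varepsilon^{-2}$ in low dimension [6].

## 3. The Normalizing Constant as an Expected Minimum

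Put $b(x)=f(x)-|x|^2/2$. This function is convex, with $0\le b(x)\le\kappa|x|^2/2$ and $|\nabla b(x)|\le\kappa|x|$. We have
$$Z=(2\pi)^{d/2}e^{-F},\qquad F=-\log\mathbb E\,e^{-b(X)},\qquad X\sim\mathcal N(0,I_d).$$
It suffices to estimate $F$ within $\varepsilon/4$.

### 3.1. Formulation of the random convex program

Let $\ell=\log(d\kappa/\varepsilon)$. For a sufficiently large universal constant $C_1$, set
$$L=\lceil C_1\ell^{3/2}\rceil,\qquad M=L^2,\qquad D=d(2M+1)^2 .$$
Let $\mathbb T=\mathbb R^2/L\mathbb Z^2$, with coordinates in $[-L/2,L/2)^2$. For $j\in\mathbb Z^2$ with $|j|_\infty\le M$, take weights $p_j\propto e^{-\pi|j|^2/L^2}$ summing to one. A vector $y=(y_j)\in\mathbb R^D$, with each $y_j\in\mathbb R^d$, defines an $\mathbb R^d$-valued field on $\mathbb T$:
$$A_zy=\sum_j\sqrt{p_j}\,\Big(\cos\frac{2\pi j\cdot z}{L}+\sin\frac{2\pi j\cdot z}{L}\Big)y_j .$$
Since $p_j=p_{-j}$,
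$$A_zA_w^{T}=\chi(z-w)I_d,\qquad \chi(z)=\sum_jp_je^{2\pi i j\cdot z/L}. \tag{1}$$
In particular, $\|A_z\|=1$. For $\xi\sim\mathcal N(0,I_D)$, define
$$B(y)=\int_{\mathbb T}b(A_zy)\,dz,\qquad G(\xi)=\min_{y\in\mathbb R^D}\Big\{\tfrac12|y-\xi|^2+B(y)\Big\}. \tag{2}$$

**Lemma 1.** $\ |L^{-2}\,\mathbb E\,G(\xi)-F|\le\varepsilon/100$.

**Remark 1.** For $d=1$ and $b(x)=\lambda x^2/2$, the quantity $L^{-2}\mathbb EG$ is essentially a Riemann sum for
$$\frac12\int_{\mathbb R^2}\frac{\lambda e^{-\pi|p|^2}}{1+\lambda e^{-\pi|p|^2}}\,dp=\frac12\log(1+\lambda)=F .$$
This calculation shows why the auxiliary space has dimension two.

### 3.2. Grid approximations

For an even integer $n\ge8M$, let $\mathbb T_n$ be the regular $n\times n$ grid in $\mathbb T$. Define $G_n$ as in (2), with $B$ replaced by
$$B_n(y)=(L/n)^2\sum_{z\in\mathbb T_n}b(A_zy).$$
The value and gradient of $B_n$ cost $n^2$ simultaneous queries.

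**Lemma 2.** *With $\tau=(8M/n)^2$,*
$$|G_n(\xi)-G(\xi)|\le\tau|\xi|^2,\qquad \operatorname{Var}(G_n)\le D,\qquad\operatorname{Var}(G_n-G)\le9\tau D .$$

Lemmas 1 and 2 are proved in Appendix A. The variance of the grid error falls at the same rate as the cost of the grid rises. All resolutions will therefore contribute about equally to the total cost.

### 3.3. Statistical properties and cost of the estimator

We now prove Theorem 1(a). Let $i_*$ be the least integer with $4^{i_*}\ge100D/\varepsilon$. For $0\le i\le i_*$, put
$$n_i=8M\,2^i,\qquad N_i=\big\lceil10^5(i_*+1)D\,4^{-i}\varepsilon^{-2}\big\rceil .$$
Let $Y_0=G_{n_0}$, and let $Y_i=G_{n_i}-G_{n_{i-1}}$ for $i\ge1$. With independent standard Gaussian vectors $\xi_{i,r}$, define
$$\widehat F=L^{-2}\sum_{i=0}^{i_*}\frac1{N_i}\sum_{r=1}^{N_i}Y_i(\xi_{i,r}). \tag{3}$$

The expectations telescope, so Lemmas 1 and 2 give $|\mathbb E\widehat F-F|\le\varepsilon/50$. Lemma 2 also gives $\operatorname{Var}(Y_i)\le81D4^{-i}$, whence $\operatorname{Var}(\widehat F)\le81\cdot10^{-5}\varepsilon^2$. By Chebyshev's inequality, $|\widehat F-\mathbb E\widehat F|\le\varepsilon/10$ except with probability $0.081$.

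We compute each minimum within $\delta|\xi|^2$, where $\delta=\varepsilon/(200(i_*+1)D)$. The expected absolute error this causes in (3) is at most $\varepsilon/100$. It therefore exceeds $\varepsilon/10$ with probability at most $0.1$. Altogether, the error is below $\varepsilon/4$ with probability greater than $3/4$.

Each objective is $1$-strongly convex and $\bar\kappa$-smooth, with $\bar\kappa=1+\kappa L^2$. Its minimizer $y^*$ satisfies $|y^*|\le|\xi|$, because the proximal map of $B_n$ is nonexpansive and fixes $0$. We use two classical guarantees for $t$ iterations [18, Theorems 3.18 and 2.1]:

- Accelerated gradient descent started at $0$ has error at most $\frac{1+\bar\kappa}2|y^*|^2e^{-(t-1)/\sqrt{\bar\kappa}}$.
- The center of gravity method, for a convex function bounded in absolute value by $W$ on a convex body in $\mathbb R^D$, has error at most $2W(1-1/e)^{t/D}$. On the ball of radius $|\xi|$ we may take $W=(1+\bar\kappa)|\xi|^2$.

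The better of the two methods needs
$$O\big(\min\{\sqrt{\bar\kappa},D\}\log(\bar\kappa/\delta)\big)=O\big(\min\{\sqrt\kappa,d\}\,\ell^7\big)$$
iterations. All the programs can be run in parallel. One iteration of all of them costs
$$\sum_i2N_in_i^2=O\big(M^2(i_*^2D\varepsilon^{-2}+4^{i_*})\big)=O\big(d\,\ell^{14}\varepsilon^{-2}\big)$$
queries. This proves Theorem 1(a). ∎

## 4. Summary of the Estimator

1. Form the maps $A_z$ of Section 3.1, which do not depend on $f$.
2. At each level $i=0,\dots,i_*$, draw $N_i$ standard Gaussian vectors.
3. For each vector, solve the program on the grid $\mathbb T_{n_i}$ and, if $i\ge1$, also on $\mathbb T_{n_{i-1}}$.
4. Combine the optimal values by (3), and return $\widehat Z=(2\pi)^{d/2}e^{-\widehat F}$.

When $\kappa\le d^2$, accelerated gradient descent suffices. The algorithm then uses $\widetilde O(d)$ arithmetic operations per query.

## 5. A Matching Lower Bound

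The hard potential has about $d/K$ independent blocks, where $K\approx\min\{\sqrt\kappa,d\}$. Each block is a smoothed maximum of random linear functions. Estimating $Z$ requires knowing the intensity of these functions to relative accuracy about $\varepsilon/d$, which takes about $d^2/\varepsilon^2$ observations. A query supplies only a constant amount of information per block.

The notation in this section and Appendix B is independent of Section 3.

### 5.1. Formulation of the hard potentials

Set
$$s=\sqrt{1000\log(d/\varepsilon)},\qquad K=\min\Big\{\sqrt\kappa,\frac d{2s^2}\Big\},\qquad k=\lceil Ks^2\rceil,\qquad m=\lfloor d/k\rfloor,$$
$$Q=20sK,\qquad\sigma=\frac1{24Q},\qquad\beta=\frac K{2000s\sqrt k},\qquad\Delta=\frac K{5000s^2}.$$
Under the hypothesis of Theorem 1(b), we have $K\ge1$, $s^2\le k\le d$, $Q\le d$ and $m\ge d/(4Ks^2)$.

For $x\in\mathbb R^k$, put $r(x)=\max\{|x|,\sqrt k/2\}$. Call $a\cdot x/r(x)$ the *score* of $a\in\mathbb R^k$ at $x$. For a finite subset $\Pi$ of the ball $\{|a|\le2\sqrt k\}$, define
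$$\Psi_\Pi(x)=\max\Big\{s\,r(x),\ \max_{a\in\Pi}a\cdot x\Big\}.$$
To smooth this function, first take the Moreau envelope $\min_u\{\Psi_\Pi(u)+\sqrt k\,|u-x|^2/\sigma\}$. Then convolve it with a smooth radial probability density supported in the ball of radius $\sigma$. Call the result $\widetilde\Psi_\Pi$.

Split the first $mk$ coordinates of $x\in\mathbb R^d$ into blocks $x^{(1)},\dots,x^{(m)}$, and let
$$f(x)=\tfrac12|x|^2+\beta\sum_{j=1}^m\Big(\widetilde\Psi_{\Pi_j}(x^{(j)})-\tfrac12s\sqrt k\Big). \tag{4}$$

**Lemma 3.** *The function $\widetilde\Psi_\Pi$ increases with $\Pi$ and satisfies $|\widetilde\Psi_\Pi-\Psi_\Pi|\le3\sigma\sqrt k$. Its germ at $x$ is unchanged by deleting points whose score is below $\Psi_\Pi(x)/r(x)-1/Q$. Every potential (4) belongs to $\mathcal F_{d,\kappa}$.*

Let $\varphi$ be the standard normal density, and put $N=Q/\varphi(s)$. Let $\nu$ be $N$ times the standard Gaussian measure on $\mathbb R^k$, restricted to $\{|a|\le2\sqrt k\}$. Under $\mathbb P_\lambda$, the sets $\Pi_j$ are independent Poisson processes of intensity $\lambda\nu$.

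### 5.2. Statistical properties of the hard potentials

Let $\pi_0$ be the probability measure on $\mathbb R^k$ with density proportional to $\exp(-|x|^2/2-\beta\widetilde\Psi_\emptyset(x))$. Put
$$w_\Pi=\exp\big(-\beta(\widetilde\Psi_\Pi-\widetilde\Psi_\emptyset)\big),\qquad W(\Pi)=\int w_\Pi\,d\pi_0,\qquad\Lambda(\lambda)=\log\mathbb E_\lambda W .$$
Then $Z=Z_0\prod_jW(\Pi_j)$ for a deterministic constant $Z_0$.

**Lemma 4.** *With $\lambda_0=\Delta/(88K)$, we have $\Lambda(\lambda_0)-\Lambda(1)\ge\Delta/4$. For every $\lambda\in(0,1]$,*
$$\mathbb P_\lambda\big(|\log(Z/Z_0)-m\Lambda(\lambda)|\le\varepsilon\big)\ge0.99 .$$

**Lemma 5.** *Let $0<\lambda<\lambda'=\lambda e^\delta\le1$, with $\delta\le1$. For an algorithm making at most $q$ local queries, the Kullback–Leibler divergence of its output law under $\mathbb P_\lambda$ from its output law under $\mathbb P_{\lambda'}$ is at most $3mq\delta^2$.*

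Lemmas 3–5 are proved in Appendix B.

### 5.3. Proof of Theorem 1(b)

Put $J=\lfloor m\Delta/(32\varepsilon)\rfloor$ and $\delta=J^{-1}\log(1/\lambda_0)$. We have $m\Delta\ge d/(20000s^4)$ and $1/\lambda_0=440000s^2$. Hence $J\ge1$ and $\delta\le1$ when the constant $C$ in the theorem is large enough.

Consider the intensities $\lambda_0e^{i\delta}$ for $0\le i\le J$. By Lemma 4, some consecutive pair $\lambda,\lambda'$ satisfies
$$m\big(\Lambda(\lambda)-\Lambda(\lambda')\big)\ge8\varepsilon .$$
Under either intensity, a successful algorithm has $\log(\widehat Z/Z_0)$ within $3\varepsilon$ of the corresponding value of $m\Lambda$ with probability at least $0.74$. Its two output laws are thus at total variation distance at least $0.48$.

Pinsker's inequality and Lemma 5 give $3mq\delta^2\ge0.46$. Up to universal constants,
$$q\gtrsim\frac{m\Delta^2}{\varepsilon^2\log^2s}\gtrsim\frac{dK}{\varepsilon^2s^6\log^2s}\gtrsim\frac{d\min\{\sqrt\kappa,d\}}{\varepsilon^2s^{10}} .$$
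This is the claimed bound. ∎

## 6. Conclusions

For $d\gtrsim\log(1/\varepsilon)$, the query complexity of strongly log-concave normalizing constants is $\widetilde\Theta(d\min\{\sqrt\kappa,d\}/\varepsilon^2)$. It is attained by solving independent convex programs, with no Markov chain or warm start. Hessians and higher derivatives can improve it by at most logarithmic factors. We have not optimized the logarithmic factors, and their exact order remains open.

## Appendix A. Dimensional reduction and grid error

Put $\theta=\ell^{-1/2}$. Call a quantity *negligible* if its norm is at most $(d\kappa L)^{C'}e^{-\theta L/16}$, where $C'$ is universal and independent of $C_1$. Write $\approx$ for equality up to a negligible term. Since $\theta L\ge C_1\ell$, such a bound is below $\varepsilon/100$ once $C_1$ is large enough.

Let $g(z)=e^{-\pi|z|^2}$. Poisson summation gives
$$g_{\rm per}(z):=\sum_{n\in\mathbb Z^2}g(z+Ln)=L^{-2}\sum_{j\in\mathbb Z^2}e^{-\pi|j|^2/L^2}e^{2\pi ij\cdot z/L}.$$
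The frequencies omitted in (1) have $|j|>L^2$. Therefore $\chi\approx g_{\rm per}$ and $\nabla\chi\approx\nabla g_{\rm per}$, uniformly. In particular,
$$\chi(z)\approx g(z),\qquad\nabla\chi(z)\approx-2\pi z\,\chi(z)\qquad\text{for }|z|\le3L/8. \tag{5}$$

For $i=1,2$, define commuting skew-symmetric matrices by $(J_iy)_j=-(2\pi j_i/L)y_{-j}$. Then $\partial_iA_z=A_zJ_i$. Hence $A_{z+w}=A_zU_w$, where $U_w=\exp(w_1J_1+w_2J_2)$ is orthogonal.

For any continuous symmetric matrix field $V$ on $\mathbb T$ with $0\preceq V\preceq\kappa I_d$, set
$$H=\Big(I_D+\int_{\mathbb T}A_v^TV(v)A_v\,dv\Big)^{-1},\qquad R(z,w)=A_zHA_w^T .$$
Then $\|R\|\le1$ and $R(z,w)^T=R(w,z)$. Introduce the matrix-valued measure
$$\mu_w(dv)=I_d\,\delta_w(dv)-V(v)R(v,w)\,dv .$$
The definition of $H$ gives
$$HA_w^T=\int A_v^T\,\mu_w(dv),\qquad R(z,w)=\int\chi(z-v)\,\mu_w(dv). \tag{6}$$

**Lemma 6.** *The following hold uniformly in $V$.*

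*(i) $R(z,w)\approx0$ if $\operatorname{dist}(z,w)\ge L/16$.*

*(ii) $A_zHJ_iHA_0^T\approx-2\pi z_iR(z,0)$ if $|z|\le L/4$.*

*(iii) $A_zH'HA_0^T\approx0$ if $|z|=L/4$ and $H'$ comes from another such field $V'$.*

*Proof.* (i) We use the Combes–Thomas argument [19] on the plane. Extend $V$ periodically and put $S=V^{1/2}$. For $\zeta\in\mathbb C^2$ with $|\operatorname{Re}\zeta|\le\theta$, let $K_\zeta$ be convolution on $L^2(\mathbb R^2;\mathbb C^d)$ with $g_\zeta(z)=e^{\zeta\cdot z}g(z)$.

For real $\zeta$, its Fourier multiplier is
$$\exp\big(-\pi|p|^2-i\zeta\cdot p+|\zeta|^2/4\pi\big),$$
and an imaginary part of $\zeta$ only translates $p$. The multiplier has nonnegative real part for $|p|\le1/\theta$. Elsewhere its modulus is at most $e^{1-\pi\ell}\le1/(2\kappa)$. Thus $\operatorname{Re}(I+SK_\zeta S)\succeq\frac12I$, and $I+SK_\zeta S$ has an inverse of norm at most $2$.

Define
$$R_\zeta(z,w)=g_\zeta(z-w)I_d-\int_{\mathbb R^2}g_\zeta(z-v)\big[S(I+SK_\zeta S)^{-1}Sg_\zeta(\cdot-w)\big](v)\,dv .$$
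By Cauchy–Schwarz, $\|R_\zeta(z,w)\|=O(\kappa)$. For imaginary $\zeta$, unitary conjugation gives $R_\zeta(z,w)=e^{\zeta\cdot(z-w)}R_0(z,w)$. By analyticity this holds for all admissible $\zeta$. Consequently,
$$\|R_0(z,w)\|=O(\kappa e^{-\theta|z-w|}).$$

Direct multiplication shows that $R_0(\cdot,w)+g*(VR_0(\cdot,w))=g(\cdot-w)I_d$. The periodization $\widetilde R(z,w)=\sum_nR_0(z+Ln,w)$ therefore satisfies the same equation on $\mathbb T$ with kernel $g_{\rm per}$. Its norm is $O(\kappa e^{-\theta\operatorname{dist}(z,w)})$.

By (6), $R$ satisfies that equation with kernel $\chi$. Since $\chi\approx g_{\rm per}$, the operator $u\mapsto u+\chi*(Vu)$ maps $(R-\widetilde R)(\cdot,w)$ to a negligible function. Its inverse is $u\mapsto u-\int R(\cdot,v)V(v)u(v)dv$, which has norm at most $1+\kappa L^2$ for the supremum norm. Hence $R\approx\widetilde R$, proving (i).

(ii) By (1) and (6),
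$$A_zHJ_iHA_0^T=\iint\partial_i\chi(v-w)\,\mu_z(dv)^T\mu_0(dw).$$
Each $\mu_z$ has total variation at most $1+\kappa L^2$. By (i), its variation outside the disc of radius $L/16$ about $z$ is negligible. When $v$ and $w$ lie in their respective discs, $|v-w|\le3L/8$. So (5) lets us replace $\partial_i\chi(v-w)$ by $-2\pi(v_i-w_i)\chi(v-w)$ throughout the integral, with negligible error.

Equation (6) now gives the exact identities
$$\iint v_i\,\chi(v-w)\,\mu_z(dv)^T\mu_0(dw)=z_iR(z,0)-\int v_iR(z,v)V(v)R(v,0)\,dv,$$
$$\iint w_i\,\chi(v-w)\,\mu_z(dv)^T\mu_0(dw)=-\int w_iR(z,w)V(w)R(w,0)\,dw .$$
Subtracting them proves (ii).

(iii) The matrix equals $\iint\chi(v-w)\,\mu'_z(dv)^T\mu_0(dw)$. On the two discs, $L/8\le|v-w|\le3L/8$, so $\chi(v-w)\approx0$ by (5). The rest of the integral is negligible by (i). ∎

**Proof of Lemma 1.** For $t\in[0,1]$, let $y=y_t(\xi)$ minimize $\frac12|y-\xi|^2+tB(y)$. Then $y+t\nabla B(y)=\xi$ and $|y|\le|\xi|$. By the implicit function theorem, $y$ is $C^1$ in $(t,\xi)$, with
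$$\partial_\xi y=H,\qquad\partial_ty=-H\nabla B(y),$$
where $H$ corresponds to $V(z)=t\nabla^2b(A_zy)$. Since $B\circ U_w=B$, we also have $y_t(U_w\xi)=U_wy_t(\xi)$.

Define
$$h_z=b(A_zy),\qquad\beta_z=\nabla b(A_zy),\qquad a=e^{-(1-t)h_0},\qquad\alpha=-(1-t)a\beta_0 .$$
Then $\nabla_\xi h_z=HA_z^T\beta_z$ and $\nabla_\xi a=HA_0^T\alpha$. Moreover, $|\beta_z|\le\kappa|\xi|$ and $|\alpha|\le\kappa a|\xi|$. All derivatives used below grow at most polynomially in $\xi$, so we may differentiate under expectations. Put
$$P(t)=\mathbb Ea,\qquad\Gamma(z)=\mathbb E[ah_z],\qquad\rho(z)=\mathbb E[\beta_z^TR(z,0)\alpha].$$
Differentiating in $t$ gives
$$P'(t)=\Gamma(0)-\int_{\mathbb T}\rho(z)\,dz. \tag{7}$$

Since $P$ can be exponentially small, errors must be measured relative to it. Jensen's inequality gives $P\ge e^{-\kappa D/2}$. Applying it again under the measure with density $a/P$, and using $a\le1$,
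$$\exp\Big(\frac{\mathbb E[a|\xi|^2]}{4P}\Big)\le\frac{\mathbb Ee^{|\xi|^2/4}}P\le2^{D/2}e^{\kappa D/2}.$$
Thus $\mathbb E[a|\xi|^2]\le4\kappa DP$. Any negligible multiple of $\mathbb E[a(|\xi|^2+D)]$ is therefore a negligible multiple of $P$. Write $\simeq$ for equality up to such a term.

From $h_{z+w}(\xi)=h_z(U_w\xi)$ we obtain $\partial_{z_i}h_z=\langle\nabla_\xi h_z,J_i\xi\rangle$ and $\mathbb Eh_z=\mathbb Eh_0$. Gaussian integration by parts gives
$$\partial_i\Gamma(z)=\mathbb E\big[a\langle\nabla_\xi h_z,J_i\xi\rangle\big]=\mathbb E\langle\nabla_\xi h_z,J_i\nabla_\xi a\rangle .$$
For smooth $h_z$, the second-derivative term vanishes because $J_i$ is skew-symmetric. Mollification extends the identity to our $C^1$ function. By Lemma 6(ii),
$$\nabla\Gamma(z)\simeq-2\pi z\,\rho(z)\qquad\text{for }|z|\le L/4 .$$
Integrate along rays from the origin and average over their direction. If $\overline\Gamma$ is the average of $\Gamma$ over the circle $|z|=L/4$, this yields
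$$\Gamma(0)-\overline\Gamma\simeq\int_{|z|\le L/4}\rho(z)\,dz\simeq\int_{\mathbb T}\rho(z)\,dz, \tag{8}$$
where the last step uses Lemma 6(i).

Let $\xi'$ be an independent copy of $\xi$. The Gaussian covariance formula reads
$$\operatorname{Cov}(h_z,a)=\int_0^1\mathbb E\big\langle(\nabla h_z)(u\xi+\sqrt{1-u^2}\,\xi'),\nabla a(\xi)\big\rangle\,du .$$
For $|z|=L/4$, Lemma 6(iii) bounds this by a negligible multiple of $\mathbb E[a|\xi|(|\xi|+|\xi'|)]$. Hence $\overline\Gamma\simeq P\,\mathbb Eh_0$. Together with (7) and (8), this gives
$$(\log P)'(t)\approx\mathbb Eh_0=L^{-2}\,\mathbb EB(y_t),$$
uniformly in $t$.

Finally, $P(1)=1$. Also $P(0)=e^{-F}$, because $A_0\xi\sim\mathcal N(0,I_d)$. The envelope theorem gives $\int_0^1B(y_t)\,dt=G(\xi)$. Integrating over $t$ proves $F\approx L^{-2}\mathbb EG$. ∎

**Proof of Lemma 2.** With $r=n/2$, take the Fejér–Korovkin kernel
$$k_1(t)=\frac2{r+1}\Big|\sum_{l=1}^r\sin\Big(\frac{\pi l}{r+1}\Big)e^{ilt}\Big|^2 .$$
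It is nonnegative and even, has mean one, and has degree less than $n/2$. Its first Fourier coefficient is $\cos(\pi/(r+1))$. The inequality $1-\cos qt\le q^2(1-\cos t)$ for integers $q$ gives
$$0\le1-\hat k_1(q)\le2\pi^2q^2/n^2 .$$

Put $k(z)=k_1(2\pi z_1/L)\,k_1(2\pi z_2/L)$. Let $T$ multiply $y_j$ by $\hat k_1(j_1)\hat k_1(j_2)$, so that $(1-\tau)I\preceq T\preceq I$. The grid integrates exactly all trigonometric polynomials of degree less than $n$ in each variable. Hence
$$A_zTy=L^{-2}\int_{\mathbb T}k(z-w)A_wy\,dw=n^{-2}\sum_{w\in\mathbb T_n}k(z-w)A_wy .$$
In both expressions the weights are nonnegative and have total mass one. Apply Jensen's inequality to the first and sum over the grid, then apply it to the second and integrate over $\mathbb T$. This gives
$$B_n(Ty)\le B(y),\qquad B(Ty)\le B_n(y). \tag{9}$$
For $|y|\le|\xi|$ we also have
$$\tfrac12|Ty-\xi|^2-\tfrac12|y-\xi|^2\le\langle(I-T)y,\xi\rangle\le\tau|\xi|^2. \tag{10}$$

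Let $y^*$ and $y_n^*$ be the minimizers for $G$ and $G_n$. Using $Ty^*$ and $Ty_n^*$ as competitors in the opposite programs, (9) and (10) give $|G_n-G|\le\tau|\xi|^2$.

They also show that $Ty_n^*$ is within $2\tau|\xi|^2$ of optimal for $G$. Strong convexity yields $|Ty_n^*-y^*|\le2\sqrt\tau|\xi|$, and so $|y_n^*-y^*|\le3\sqrt\tau|\xi|$.

Now $\nabla G=\xi-y^*$ and $\nabla G_n=\xi-y_n^*$. Moreover, $|\xi-y_n^*|\le|\xi|$, by comparison with $y=0$. The Gaussian Poincaré inequality $\operatorname{Var}(h)\le\mathbb E|\nabla h|^2$ gives both variance bounds. ∎

## Appendix B. Properties of the hard potentials

**Proof of Lemma 3.** The function $\Psi_\Pi$ is convex and $2\sqrt k$-Lipschitz. The minimum in its Moreau envelope is therefore attained within distance $\sigma$ of $x$. The envelope is convex, is $2\sqrt k$-Lipschitz, lies within $\sigma\sqrt k$ of $\Psi_\Pi$, and has a $(2\sqrt k/\sigma)$-Lipschitz gradient. Convolution makes it smooth and changes it by at most $2\sigma\sqrt k$. Both operations preserve order. This proves the first assertion.

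The germ of $\widetilde\Psi_\Pi$ at $x$ depends only on $\Psi_\Pi$ within distance $3\sigma$ of $x$. On that ball, $\Psi_\Pi(u)-a\cdot u$ differs from its value at $x$ by at most $12\sigma\sqrt k\le r(x)/Q$. A point with score below $\Psi_\Pi(x)/r(x)-1/Q$ thus never attains the maximum there.

For $|x|\le s/4$ we have $\Psi_\Pi(x)=s\sqrt k/2$. Hence $f(0)=0$ and $\nabla f(0)=0$. Finally,
$$0\preceq\beta\nabla^2\widetilde\Psi_\Pi\preceq\frac{2\beta\sqrt k}\sigma I=0.48K^2I\preceq(\kappa-1)I .\qquad∎$$

We next record three estimates on $\nu$. Before restriction to the ball, the score at $x\ne0$ is a centered Gaussian variable of variance at most one. Its density at any $u\ge1$ is at most $\varphi(u)$. At $x=0$, all scores vanish. Thus, for every $x$ and every $u\ge s$,
$$\nu\{u-1/Q\le\text{score}\le u\}\le N\varphi(s-1/Q)/Q\le e^{s/Q}<2. \tag{11}$$
The set $S_x$ of points with score at least $s-1/Q$ satisfies
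$$\nu(S_x)\le2+Q/s\le22K. \tag{12}$$
If $|x|\ge\sqrt k/2$, the variance equals one. The Gaussian measure of $\{|a|>2\sqrt k\}$ is at most $e^{-0.8k}$, and $N\le51ke^{k/2}$. Since $k\ge s^2\ge1000$,
$$\nu\{\text{score}\ge s+1/s\}\ge(Q/s)e^{-2-2/s^2}-Ne^{-0.8k}\ge2K. \tag{13}$$

**Proof of Lemma 4.** By Lemma 3, $w_\Pi(x)\in(0,1]$ decreases with $\Pi$ and depends only on $\Pi\cap S_x$. It equals one when this intersection is empty. By (12),
$$\Lambda(\lambda_0)\ge-22K\lambda_0=-\Delta/4 .$$

If some point has score at least $s+1/s$, then
$$-\log w_\Pi(x)\ge\beta\big(r(x)/s-6\sigma\sqrt k\big)\ge\Delta .$$
The Gaussian measure of $\{|x|<\sqrt k/2\}$ is at most $e^{-0.3k}$. The function $\beta\widetilde\Psi_\emptyset$ is nonnegative and has Gaussian mean at most $2\beta s\sqrt k\le K$. Jensen's inequality therefore gives
$$\pi_0\{|x|<\sqrt k/2\}\le e^{K-0.3k}\le e^{-K}/8 .$$
Using (13),
$$\mathbb E_1W\le e^{-\Delta}+(1-e^{-\Delta})\big(e^{-2K}+e^{-K}/8\big)\le e^{-\Delta}(1+\Delta/2)\le e^{-\Delta/2}.$$
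This proves the first assertion.

For concentration, fix $x,x'$ and let $\Pi'$ be $\Pi$ with its points in $S_x\cap S_{x'}$ removed. The variables $w_{\Pi'}(x)$ and $w_{\Pi'}(x')$ are independent, and they dominate $w_\Pi(x)$ and $w_\Pi(x')$. Independently of $\Pi'$, no point is removed with probability at least $e^{-\nu(S_x\cap S_{x'})}$. Therefore
$$\mathbb E_\lambda[w_\Pi(x)w_\Pi(x')]\le e^{2\nu(S_x\cap S_{x'})}\,\mathbb E_\lambda w_\Pi(x)\,\mathbb E_\lambda w_\Pi(x'). \tag{14}$$

If the cosine of the angle between $x$ and $x'$ is at most $1/2$, a Gaussian tail bound in the direction $x/|x|+x'/|x'|$ gives
$$\nu(S_x\cap S_{x'})\le Ne^{-\frac23(s-1/Q)^2}\le3Qe^{-s^2/6}.$$
The measure $\mathbb E_\lambda w_\Pi(x)\,\pi_0(dx)$ is rotation invariant. Two independent uniform directions have cosine above $1/2$ with probability at most $e^{-k/8}$. Integrating (14), and using (12) on this exceptional event, we find
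$$\frac{\mathbb E_\lambda W^2}{(\mathbb E_\lambda W)^2}\le\exp\big(6Qe^{-s^2/6}\big)+e^{44K-k/8}\le1+(\varepsilon/d)^{10}.$$
By Chebyshev's inequality and a union bound, with probability at least $0.99$ all $m$ ratios $W(\Pi_j)/\mathbb E_\lambda W$ lie within $\varepsilon/(2d)$ of one. Summing their logarithms completes the proof. ∎

**Proof of Lemma 5.** We give the algorithm a stronger oracle. In each block it maintains an explored region $U$, initially empty, in which all points of $\Pi$ have been revealed. For a query whose component in that block is $x$, it acts as follows.

1. Scan the complement of $U$ in decreasing order of score, stopping at the first point of $\Pi$ or at score $s$. Reveal the stopping score $u$ and the point, if there is one.
2. Reveal all remaining points with score in $[u-1/Q,u]$, and add $\{\text{score}\ge u-1/Q\}$ to $U$.

Since $\Psi_\Pi(x)/r(x)\ge u$, Lemma 3 shows that the revealed points determine the answer to the local query. Each scan runs a marked Poisson process up to a stopping time. By the strong Markov property, conditionally on the history, the unexplored parts of the blocks remain independent Poisson processes with their original intensities.

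In step 1, parametrize the scan by the $\nu$-mass swept. The outcome is a censored exponential variable of rate $\lambda$, together with a location whose conditional law does not depend on $\lambda$. Its conditional divergence is at most that between the uncensored exponential laws, namely $e^\delta-1-\delta\le\delta^2$.

By (11), step 2 observes a Poisson process on a region of $\nu$-mass at most $2$. Its conditional divergence is at most $2\lambda(e^\delta-1-\delta)\le2\delta^2$.

The algorithm's own randomness has the same law under both intensities. The chain rule over $m$ blocks and $q$ queries bounds the divergence of the full history by $3mq\delta^2$. The output is a function of that history, so the same bound applies to it. ∎
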